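\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\mg}{\mathfrak{g}}
\newcommand{\de}{\partial}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[PMC surfaces in closed manifolds]{Surfaces of prescribed mean curvature and bounded genus in closed manifolds of any dimension}
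\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\M$ be a closed oriented Riemannian manifold of dimension $n\geq3$ and let $\Omega$ be a closed $3$-form on $\M$. We prove that, for almost every $\lambda$, there is a closed branched surface in $\M$ whose mean curvature vector is prescribed by $\lambda\Omega$. Its genus is at most the multisection genus of $\M$. Nothing is assumed about the topology or the curvature of $\M$, or about the size or the cohomology class of $\Omega$. The null set of exceptional values cannot be removed in general.

The proof is a min-max argument for a multivalued action over an $(n-2)$-parameter family of surfaces. Following an idea of Gaia and Li, we apply Struwe's monotonicity trick to the mean curvature and to the penalization parameters together.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Main results}

This paper proves the following existence theorem for surfaces of prescribed mean curvature (PMC) in arbitrary codimension.

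\begin{thm}\label{main}
Let $(\M^n,g)$, $n\geq 3$, be a closed, connected, oriented Riemannian manifold with multisection genus $\mg(\M)$. Let $\Omega$ be a smooth closed $3$-form on $\M$. For almost every $\lambda\in\R$ there is a $\lambda\Omega$-surface in $\M$ of genus at most $\mg(\M)$.
\end{thm}

To explain the terms, embed $\M$ isometrically in $\R^Q$ and define $\bH:\Lambda^2T\M\to T\M$ by $\langle\bH(X,Y),Z\rangle=\Omega(Z,X,Y)$. A \emph{$\lambda\Omega$-surface} is a non-constant, smooth, weakly conformal map $u$ from a closed connected Riemann surface to $\M$ such that
\begin{equation}\label{sys}
(\Delta u)^\top=\lambda\,\bH(u_x,u_y)
\end{equation}
in conformal coordinates. Here $\top$ is the projection to $T\M$. Such a map is a branched immersion with mean curvature vector $\lambda\bH(e_1,e_2)$, where $(e_1,e_2)$ is an oriented orthonormal tangent frame. It is a critical point of
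\[
\Area(u)+\lambda V(u),
\]
where $V(u)$ is the integral of $\Omega$ over a $3$-chain swept out by $u$. The number $\mg(\M)$ is finite and depends only on the smooth manifold; see Subsection \ref{ss:sweep}. It is the Heegaard genus if $n=3$ and the trisection genus if $n=4$. A non-orientable manifold can be treated through its oriented double cover.

S.-T. Yau \cite[Problem 59]{Yau} asked which functions on $\R^3$ are the mean curvature of a closed surface of given genus. R. Gao and M. Zhu \cite{GZ} posed the corresponding problem for a tensor $\bH$ on a closed manifold of any dimension. They solved it for spheres and generic multiples of $\bH$ when the fundamental group is finite. Their method, like that of D. R. Cheng and X. Zhou \cite{CZ1} for constant mean curvature (CMC) spheres, needs a non-trivial higher homotopy group. So it does not apply to aspherical manifolds.

F. Gaia and X. Li \cite{GL} recently removed this restriction for $n=3$ and $\Omega=\vol_g$. Their idea has three parts. One sweeps out $\M$ by Heegaard surfaces, which collapse to graphs at the ends. One adds a penalization that keeps the conformal class in a compact set. Finally, one uses the monotonicity of the width in the mean curvature and in the penalization parameter, which bounds the area and shows that the penalization disappears in the limit. We use this scheme to prove Theorem \ref{main}, which settles the existence part of the problem of Gao and Zhu, with a genus bound, for almost every multiple of every closed $3$-form on every closed manifold.

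Already in dimension three the theorem goes beyond \cite{GL}. Taking $\Omega=h\vol_g$ gives the following.

\begin{corollary}\label{cor}
Let $\M^3$ be closed, connected and oriented, and let $h\in C^\infty(\M)$ be arbitrary. For almost every $\lambda$ there is a closed branched immersed surface with mean curvature $\lambda h$ whose genus is at most the Heegaard genus of $\M$.
\end{corollary}

In two situations no exceptional values occur. We write $\|\cdot\|$ for the supremum of the comass of a form.

\begin{thm}\label{every}
Let $\M$ and $\Omega$ be as in Theorem \ref{main}. There is an $\Omega$-surface of genus at most $\mg(\M)$ if
\begin{enumerate}
\item $\Omega=d\beta$ with $\|\beta\|<1$, or
\item the sectional curvature of $\M$ is at most $-\kappa^2<0$ and $\|\Omega\|<2\kappa$.
\end{enumerate}
\end{thm}

Since $\mg(\mathbb S^3)=0$, the next result shows that ``almost every'' is necessary in Theorem \ref{main} and that the constant in Theorem \ref{every}(1) is optimal.

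\begin{proposition}\label{sharp}
The round sphere $\mathbb S^3$ carries a smooth $2$-form $\beta$ with $\|\beta\|=1$ for which there is no $d\beta$-surface of genus zero.
\end{proposition}

The surfaces are obtained as limits of almost conformal solutions of \eqref{sys}. Let $E(u)=\frac12\int|du|^2$, and let $\Phi(u)=\langle u_z,u_z\rangle\,dz^2$ be the Hopf differential.

\begin{thm}\label{cpt}
Let $\lambda_j\to\lambda$. Let $u_j:\Sigma_j\to\M$ be smooth solutions of \eqref{sys} with parameter $\lambda_j$, defined on closed connected Riemann surfaces of genus at most $q$. Suppose that
\[
0<a\leq E(u_j)\leq A\qquad\text{and}\qquad\|\Phi(u_j)\|_{L^1}\to0 .
\]
Then there is a $\lambda\Omega$-surface of genus at most $q$ and area at most $A$.
\end{thm}

\begin{rmk}
We bound the genus from above and do not prescribe it. We make no claim about embeddedness or the Morse index. Our subject is the case $\Omega\neq0$. For minimal surfaces the closest work is \cite{CZ2}, which proves existence in dimensions four and five.
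\end{rmk}

The example in Proposition \ref{sharp} only excludes spheres, so we do not know the answer to the following.

\begin{question}
Does every closed $3$-form on a closed Riemannian manifold admit an $\Omega$-surface of some genus?
\end{question}

\subsection{Related background on minimal and PMC surfaces}

Minimal spheres were constructed by J. Sacks and K. Uhlenbeck \cite{SU} by means of the $\alpha$-energy. In higher genus the conformal structure has to vary as well. This was done for minimizers by R. Schoen and S.-T. Yau \cite{SY}, for min-max surfaces by X. Zhou \cite{Zhou}, and along a flow by M. Rupflin and P. Topping \cite{RT}. The viscosity method of T. Rivière \cite{Riv2} and A. Pigati and T. Rivière \cite{PR} penalizes the second fundamental form instead, and it is the method used in \cite{GL}. Cheng and Zhou \cite{CZ2} built non-trivial families of surfaces of fixed genus in closed $4$- and $5$-manifolds. Proposition \ref{sweep} gives such families in all dimensions, using the multisections of \cite{BCGM,CMRZ}.

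By a theorem of M. Grüter \cite{Gru}, the functionals $E(u)+\int u^*\beta$ are essentially all the conformally invariant quadratic Lagrangians in two dimensions. Their critical points solve \eqref{sys} with $\lambda\Omega=d\beta$. For large or non-exact $\Omega$ the action need not control the area. M. Struwe \cite{Str} overcame this for almost every mean curvature by his monotonicity trick, and T. Lamm \cite{Lamm} used the same trick to obtain an entropy condition for the $\alpha$-energy. The $\alpha$-energy with a mean curvature term is the functional of \cite{GZ}. In codimension one, X. Zhou and J. Zhu \cite{ZZ} developed a min-max theory for PMC hypersurfaces, without a topological genus bound. The one-dimensional counterpart of Theorem \ref{main} is the existence of closed magnetic geodesics at almost every energy; see L. Asselle and G. Benedetti \cite{AB}.

\subsection{Overview of the arguments}

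Let $\Sigma$ be the central surface of a multisection. We construct a family of maps $\Sigma\to\M$, indexed by an $(n-2)$-simplex, which has non-zero degree and has zero area over the boundary of the simplex.

We do not use the curvature penalization of \cite{GL}. We work instead with
\[
s\bigl(E_\alpha(u,\tau)+\delta P(\tau)\bigr)+V(u),\qquad s=1/\lambda,
\]
where $\tau$ lies in Teichmüller space and $P$ is proper and Lipschitz. The parameter $\alpha$ gives compactness in $u$, and $\delta$ gives compactness in $\tau$. We let $\alpha$ and $\delta$ depend steeply on $s$. The width is then monotone in $s$, and one bound on its derivative controls the energy, the entropy and $\delta P$ at once.

The periods of $V$ may be dense in $\R$, so the value of the action does not tell us that a map is non-trivial. We show instead that a slice of small energy is never close to the top of a family. Letting $\alpha\to1$ we obtain either a sphere or a solution of \eqref{sys} with $\|\Phi\|_{L^1}=O(\delta)$. Then we let $\delta\to0$ and apply Theorem \ref{cpt}.

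\subsection{Organization of the paper}
Section \ref{s:prelim} introduces the functionals. Section \ref{s:conv} studies the two limits and proves Theorem \ref{cpt}. Section \ref{s:exist} contains the min-max argument and the proof of Theorem \ref{main}. Section \ref{s:exc} proves Theorem \ref{every} and Proposition \ref{sharp}.

\section{Preliminaries}\label{s:prelim}

Throughout, $\Sigma$ is a closed connected oriented surface and $\Pi$ is the nearest point projection onto $\M\subset\R^Q$.

\begin{lemma}\label{facts}
Let $u$ be a smooth non-constant solution of \eqref{sys} on a connected Riemann surface.
\begin{enumerate}
\item $\Phi(u)$ is holomorphic.
\item Near each point, $u_z=z^m\zeta$ with $m\geq0$ and $\zeta$ smooth and nowhere zero. If $u$ is weakly conformal, its oriented tangent planes therefore extend smoothly over the branch points.
\item If the domain is a closed surface minus finitely many points and $E(u)<\infty$, then $u$ extends smoothly over these points. In particular, a solution of finite energy on $\C$ gives a $\lambda\Omega$-surface of genus zero.
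\item The area of a $\lambda\Omega$-surface has a positive lower bound, which is uniform for bounded $\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
The right side of \eqref{sys} is orthogonal to $u_x$ and $u_y$, which gives (1). The equation can be written $\nabla_{\bar z}u_z=-\frac{i\lambda}2\bH(u_z,u_{\bar z})$. Thus $u_z$ is annihilated by a smooth $\bar\de$-operator on $u^*T\M\otimes\C$, and (2) follows from the Koszul--Malgrange theorem.

In (3), $u$ is a weak $W^{1,2}$ solution across the punctures, because points have zero capacity. Since $\Omega$ is alternating, the system has the form $\Delta u=\omega\cdot\nabla u$ with $\omega\in L^2$ antisymmetric. Weak solutions of such systems are continuous \cite{Riv1}, and continuous solutions of \eqref{sys} are smooth. On the sphere $\Phi(u)=0$ by (1).

Finally, a $\lambda\Omega$-surface has bounded mean curvature in $\R^Q$, so (4) follows from the monotonicity formula.
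\end{proof}

\subsection{The volume term}

For $p>2$ let $\X^p=W^{1,p}(\Sigma,\M)$. This is a closed smooth submanifold of $W^{1,p}(\Sigma,\R^Q)$, and so a complete Finsler manifold. For uniformly close $u,u'\in\X^p$ put
\[
V(u,u')=\int_{[0,1]\times\Sigma}K^*\Omega,\qquad K(t,x)=\Pi\bigl((1-t)u(x)+tu'(x)\bigr).
\]
Since $d\Omega=0$, Stokes' theorem and the density of smooth maps give $V(u,u')+V(u',u'')=V(u,u'')$ for close triples. Summing along paths defines, up to a constant, a $C^1$ function $V$ on the universal cover of each component of $\X^p$. Its differential
\begin{equation}\label{dV}
dV_u(w)=\int_\Sigma\Omega(w,u_x,u_y)\,dx\,dy
\end{equation}
is well defined on $\X^p$ itself.

We use the isoperimetric inequality of Federer and Fleming \cite{FF} in the following form.
\begin{itemize}
\item[(FF)] There are $\varepsilon_0,C>0$ such that every integral $k$-cycle $T$ in $\M$, with $1\leq k\leq n$ and mass $\mathbf M(T)<\varepsilon_0$, bounds an integral current of mass at most $C\,\mathbf M(T)^{(k+1)/k}$. For $k=n$ this means $T=0$.
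\end{itemize}

\begin{lemma}\label{small}
There are $\varepsilon_1,C_1>0$ and a function $V^\flat$ on $\{u\in\X^p:\Area(u)<\varepsilon_1\}$ such that
\[
|V^\flat(u)|\leq C_1\Area(u)^{3/2},
\]
and such that $V-V^\flat$ is constant along every continuous path in this set. The constants depend only on $\M$ and $\Omega$.
\end{lemma}
\begin{proof}
By smooth approximation and the closure theorem, $u_\#[\Sigma]$ is an integral cycle of mass at most $\Area(u)$. Choose a filling $B_u$ by (FF) and set $V^\flat(u)=B_u(\Omega)$.

As $u'\to u$ in $\X^p$, the integral current $K_\#([0,1]\times\Sigma)$ has mass tending to zero. So if $\varepsilon_1$ is small and $u'$ is close to $u$, the $3$-cycle $K_\#([0,1]\times\Sigma)+B_u-B_{u'}$ has mass less than $\varepsilon_0$. It is then a boundary, and it vanishes on $\Omega$. This says $V(u,u')=V^\flat(u')-V^\flat(u)$.
\end{proof}

\subsection{Teichmüller space}

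Let $\T$ be the Teichmüller space of $\Sigma$, which is a point for the sphere. Fix a smooth family of metrics $\gamma_\tau$ on $\Sigma$ such that $\gamma_\tau$ represents $\tau\in\T$. Write $E(u,\tau)$ for the energy with respect to $\gamma_\tau$. We recall three classical facts; see \cite{EE} for the first and \cite{Gar} for the others.
\begin{itemize}
\item[(T1)] Let $h_b$ be a $C^\infty$-continuous family of metrics on $\Sigma$. Then there are $\tau_b\in\T$ and orientation preserving conformal diffeomorphisms $f_b:(\Sigma,\gamma_{\tau_b})\to(\Sigma,h_b)$ that depend continuously on $b$, in the $C^\infty$ topology for $f_b$.
\item[(T2)] The Teichmüller metric is a continuous Finsler metric whose closed balls are compact. Smoothing half the distance from a point, we get a smooth proper function $P:\T\to[0,\infty)$ with $\|dP\|\leq1$.
\item[(T3)] The cotangent space $T^*_\tau\T$ is the space of holomorphic quadratic differentials with the $L^1$ norm. If $\Phi(u)$ is holomorphic on $(\Sigma,\gamma_\tau)$, then $\de_\tau E(u,\tau)$ is a fixed non-zero multiple of $\Phi(u)$.
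\end{itemize}

\subsection{The perturbed functional}

For $1<\alpha<2$ and $(u,\tau)\in\X^{2\alpha}\times\T$, write $W=1+|du|^2_{\gamma_\tau}$ and set
\[
E_\alpha(u,\tau)=\frac12\int_\Sigma(W^\alpha-1)\,d\vol_{\gamma_\tau},\qquad
\cS_\alpha(u,\tau)=\frac12\int_\Sigma W^\alpha\log W\,d\vol_{\gamma_\tau}.
\]
We call $\cS_\alpha$ the entropy. By convexity in $\alpha$,
\begin{equation}\label{convex}
E_\alpha\geq E\geq\Area,\qquad E_{\alpha'}-E_\alpha\geq(\alpha'-\alpha)\cS_\alpha\quad\text{for }\alpha'>\alpha .
\end{equation}
For $\delta>0$ put $\A_{\alpha,\delta}=E_\alpha+\delta P$. This is a $C^1$ function on $\X^{2\alpha}\times\T$. By \eqref{dV}, the differential of $\A_{\alpha,\delta}+\lambda V$ is well defined there.

\begin{lemma}\label{reg}
There is $\alpha_0\in(1,2)$ with the following property. If $1<\alpha<\alpha_0$ and $(u,\tau)$ is a critical point of $\A_{\alpha,\delta}+\lambda V$, then $u$ is smooth and
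\begin{gather}
(\Delta u)^\top+(\alpha-1)\,du(\nabla\log W)=\frac{\lambda}{\alpha W^{\alpha-1}}\,\bH\bigl(du(e_1),du(e_2)\bigr),\label{EL}\\
\de_\tau E_\alpha(u,\tau)+\delta\,dP(\tau)=0.\label{ELtau}
\end{gather}
The operators and the orthonormal frame $(e_1,e_2)$ are those of $\gamma_\tau$.
\end{lemma}
\begin{proof}
For $\lambda=0$ the regularity is \cite[Proposition 2.3]{SU}, and the proof is unchanged in general; compare \cite{GZ}. Indeed, $u$ is continuous. In charts it solves a divergence form elliptic system with natural growth of exponent $2\alpha$. The new term is a quadratic polynomial in $du$ with smooth coefficients, so it satisfies the same growth conditions. Difference quotients give $u\in W^{2,2}$ \cite[\S1.11]{Mor}, and \eqref{EL} holds almost everywhere.

The second term of \eqref{EL} is at most $2(\alpha-1)|\nabla^2u|$. For $\alpha$ near $1$ the principal part is therefore a small perturbation of $\Delta$, and $u\in W^{2,4}$. Schauder estimates give smoothness.
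\end{proof}

\begin{lemma}\label{PS}
Fix $\alpha,\delta,\lambda$. Suppose that $\A_{\alpha,\delta}(u_j,\tau_j)$ is bounded and that $\|d(\A_{\alpha,\delta}+\lambda V)(u_j,\tau_j)\|\to0$. Then a subsequence converges in $\X^{2\alpha}\times\T$ to a critical point.
\end{lemma}
\begin{proof}
Since $P$ is proper, we may assume that $\tau_j\to\tau$, and that $u_j\to u$ weakly in $W^{1,2\alpha}$ and uniformly. Let $w_j$ be the projection of $u_j-u$ to $T_{u_j}\M$. These fields are bounded in $W^{1,2\alpha}$ and tend to zero uniformly, so $dV_{u_j}(w_j)\to0$. Hence $\de_uE_\alpha(u_j,\tau_j)(w_j)\to0$.

Up to a term tending to zero in $L^{2\alpha}$, $dw_j$ is the tangential part of $du_j-du$. As $du_j$ is tangential, we obtain, in the metric $\gamma_\tau$,
\[
\int_\Sigma\bigl\langle(1+|du_j|^2)^{\alpha-1}du_j-(1+|du|^2)^{\alpha-1}du,\ du_j-du\bigr\rangle\to0 .
\]
The term containing $(1+|du|^2)^{\alpha-1}du$ was inserted using weak convergence. The integrand is at least $c|du_j-du|^{2\alpha}$, so the convergence is strong.
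\end{proof}

\section{The convergence of critical points}\label{s:conv}

\subsection{Asymptotic behavior as $\alpha\to1$}

The coefficient $W^{1-\alpha}$ in \eqref{EL} could change the mean curvature of a bubble. The entropy condition rules this out.

\begin{proposition}\label{alpha}
Fix $\lambda$ and $\delta>0$. Let $\alpha_k\downarrow1$, and let $(u_k,\tau_k)$ be critical points of $\A_{\alpha_k,\delta}+\lambda V$ such that
\[
\A_{\alpha_k,\delta}(u_k,\tau_k)\leq A,\qquad(\alpha_k-1)\,\cS_{\alpha_k}(u_k,\tau_k)\to0 .
\]
Then one of the following holds.
\begin{enumerate}
\item There is a $\lambda\Omega$-surface of genus zero and area at most $A$.
\item A subsequence converges in $C^1(\Sigma,\M)\times\T$ to a pair $(u,\tau)$. The map $u$ is a smooth solution of \eqref{sys} on $(\Sigma,\gamma_\tau)$, and $\|\Phi(u)\|_{L^1}\leq C\delta$ for a universal constant $C$.
\end{enumerate}
\end{proposition}
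\begin{proof}
We may assume that $\tau_k\to\tau$. By \eqref{EL},
\begin{equation}\label{ineq}
|\Delta u_k|\leq2(\alpha_k-1)|\nabla^2u_k|+C|du_k|^2 ,
\end{equation}
and this inequality is invariant under rescaling of the domain. For large $k$ the first term on the right can be absorbed in the Calderón--Zygmund estimate. So a bound on the gradient gives local bounds in $W^{2,4}\subset C^{1,1/2}$.

Suppose first that $\sup|du_k|$ is bounded. A subsequence then converges in $C^1$ and weakly in $W^{2,4}$. The limit solves \eqref{sys} and is smooth. Passing to the limit in \eqref{ELtau} gives $\de_\tau E(u,\tau)=-\delta\,dP(\tau)$. Now (2) follows from Lemma \ref{facts}(1), (T2) and (T3).

Otherwise, along a subsequence, $r_k^{-1}:=\sup|du_k|=|du_k|(x_k)\to\infty$. Let $v_k(y)=u_k(\exp_{x_k}(r_ky))$. By \eqref{ineq}, we may assume that $v_k\to v$ in $C^1_{\rm loc}(\C)$ and weakly in $W^{2,4}_{\rm loc}$. We have $|dv|(0)=1$ and $E(v)\leq A$.

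On a disc of fixed radius $|dv_k|\geq\frac12$, so $\cS_{\alpha_k}(u_k,\tau_k)\geq c\log\bigl(1+(2r_k)^{-2}\bigr)$. The entropy condition gives $(\alpha_k-1)\log r_k\to0$. Therefore
\[
1\leq W^{\alpha_k-1}\leq(1+r_k^{-2})^{\alpha_k-1}\to1 .
\]
Thus $v$ solves \eqref{sys} with the same $\lambda$, and (1) follows from Lemma \ref{facts}(3).
\end{proof}

\subsection{Degeneration of the conformal structure}

We use Deligne--Mumford compactness in its plumbing form; see \cite[Chapters XI--XII]{ACG}. In genus one we first mark a point, and in genus zero there is nothing to degenerate.

Let $\Sigma_j$ be closed connected Riemann surfaces of the same genus. After passing to a subsequence, there is a closed Riemann surface $(S,J)$, possibly disconnected, whose components have at most that genus. It carries finitely many pairs of disjoint coordinate discs, and complex structures $J_j\to J$ which equal $J$ near these discs. The surface $\Sigma_j$ is obtained from $(S,J_j)$ by joining the two discs of each pair through a relation $zw=t_j$, with $0\neq t_j\to0$.

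Choose smoothly convergent conformal metrics that equal $|dz|^2/|z|^2$ on the punctured discs. They descend to $\Sigma_j$. Then $\Sigma_j$ is the union of a fixed compact surface $S_0$, on which the metrics converge, and finitely many long flat cylinders $[0,L_j]\times\mathbb S^1$.

\begin{proof}[Proof of Theorem \ref{cpt}]
Pass to a subsequence as above. Let $m_j=\sup|du_j|$ in these metrics, attained at $x_j$. We may assume that $m_j\to m\in[0,\infty]$.

If $m=\infty$, rescale at $x_j$ by the factor $m_j$. Elliptic estimates give a non-constant solution of \eqref{sys} on $\C$ with energy at most $A$. We conclude by Lemma \ref{facts}(3).

If $0<m<\infty$, the pointed surfaces $(\Sigma_j,x_j)$ subconverge either to a component of $S$ with finitely many punctures or to $\R\times\mathbb S^1$. The maps subconverge locally smoothly to a non-constant solution with energy at most $A$. It is weakly conformal because $\|\Phi(u_j)\|_{L^1}\to0$. Again Lemma \ref{facts}(3) gives the required surface.

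It remains to exclude $m=0$. In this case the energy on $S_0$ tends to zero. On each cylinder use coordinates $(t,\theta)$, and let $\bar u_j(t)$ be the mean of $u_j$ in $\theta$. Then $|u_j-\bar u_j|\leq Cm_j$ and $|\Delta u_j|\leq C|du_j|^2$. Multiply $\Delta u_j$ by $u_j-\bar u_j$ and integrate by parts over the cylinder. Since $d\bar u_j$ is $L^2$-orthogonal to $d(u_j-\bar u_j)$, we get
\[
\int|\de_\theta u_j|^2\leq\int|d(u_j-\bar u_j)|^2\leq Cm_j^2+Cm_jA\to0 .
\]
Also $|\de_tu_j|^2\leq|\de_\theta u_j|^2+4|\Phi(u_j)|$. Hence $E(u_j)\to0$, which contradicts $E(u_j)\geq a$.
\end{proof}

\section{Existence of PMC surfaces in closed manifolds}\label{s:exist}

\subsection{Sweep-outs from multisections}\label{ss:sweep}

A \emph{multisection} of $\M$ is a decomposition $\M=X_1\cup\dots\cup X_{n-1}$ into compact pieces, meeting along smooth submanifolds with corners, with two properties \cite{BCGM}. First, for each non-empty proper subset $I\subset\{1,\dots,n-1\}$, the set $X_I=\bigcap_{i\in I}X_i$ is a $1$-handlebody of dimension $n+1-|I|$. Second, the intersection of all the pieces is a closed connected oriented surface $\Sigma$. The least genus of such a $\Sigma$ is $\mg(\M)$.

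\begin{thm}[{Courte--Moussard--Ren--Zhou \cite[Theorem 1.1]{CMRZ}}]
Every closed smooth manifold of dimension at least three admits a multisection.
\end{thm}

Fix a multisection with central surface $\Sigma$ of genus $\mg(\M)$. Triangulate $\M$ so that each $X_i$ is a subcomplex. Let $U_i$ be the union of the open stars, in the barycentric subdivision, of the vertices lying in $X_i$. Then $U_I=\bigcap_{i\in I}U_i$ deformation retracts onto $X_I$. So the $U_i$ form an open cover, each $U_I$ with $I$ proper is homotopy equivalent to a finite graph, and
\begin{equation}\label{nonzero}
[\Sigma]\neq0\quad\text{in }H_2(U_1\cap\dots\cap U_{n-1}).
\end{equation}
This is all that we shall use. Let
\[
D=\Bigl\{b\in\R^{n-1}:b_i\geq0,\ \textstyle\sum_i b_i=1\Bigr\}.
\]

\begin{proposition}\label{sweep}
There is a smooth map $F:D\times\Sigma\to\M$ such that $F_b=F(b,\cdot)$ has rank at most one everywhere when $b\in\de D$, and $F_\#[D\times\Sigma]$ is a non-zero $n$-cycle.
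\end{proposition}
\begin{proof}
\emph{Step 1: each proper $U_I$ has a smooth homotopy $R_I^t:U_I\to U_I$, $t\in[0,1]$, with $R_I^0=\mathrm{id}$ and $R_I^1$ of rank at most one.}

Write $\mathrm{id}\simeq j\circ r$, where $r:U_I\to\Gamma$ and $j:\Gamma\to U_I$ for a graph $\Gamma$. We may take $j$ smooth on the edges and constant near each vertex. We may take $r$ smooth over the complement of a smaller neighborhood of the vertices. Then $j\circ r$ is smooth and has rank at most one. Homotopic smooth maps are smoothly homotopic, which proves the claim.

\emph{Step 2: definition of $F$.}

Let $\chi:\R\to[0,1]$ be smooth, with $\chi=0$ on $(-\infty,\frac1{2n^2}]$ and $\chi=1$ on $[\frac1{n^2},\infty)$. For non-empty proper $I$ put
\[
t_I(b)=\prod_{i\in I,\ j\notin I}\chi(b_i-b_j).
\]
The sets $I$ with $\min_{i\in I}b_i>\max_{j\notin I}b_j$ form a chain $I_1\subset\dots\subset I_l$. All other functions $t_I$ vanish near $b$. Define
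\[
F(b,x)=R_{I_1}^{t_{I_1}(b)}\circ\dots\circ R_{I_l}^{t_{I_l}(b)}(x),\qquad x\in\Sigma\subset\M ,
\]
with $F(b,x)=x$ if the chain is empty. The composition makes sense because $\Sigma\subset U_{I_l}\subset\dots\subset U_{I_1}$. Since $R_I^0=\mathrm{id}$, the same formula holds near $b$, so $F$ is smooth. The set $I_1$ contains every index at which $b$ is maximal. Thus
\begin{equation}\label{carrier}
F(b,x)\in U_i\qquad\text{whenever }b_i=\max_jb_j .
\end{equation}

If $b\in\de D$, its largest coordinate is at least $\frac1{n-1}$ and its smallest is $0$. So, when the coordinates are put in order, some consecutive gap is at least $n^{-2}$. Then some $t_I(b)$ equals $1$, and $F_b$ has rank at most one. It follows that
\begin{equation}\label{vanish}
F_\#[\sigma\times\Sigma]=0\qquad\text{for every polyhedral chain }\sigma\text{ in }\de D .
\end{equation}

\emph{Step 3: the cycle is not zero.}

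We compute homology with compactly supported integral currents \cite{FF}. Put $D^0=D$ and $Y_0=\M$. For $1\leq k\leq n-2$ put
\[
D^k=\{b\in D:b_1=\dots=b_k=\max_{j>k}b_j\},\qquad
Y_k=U_1\cap\dots\cap U_k\cap\bigcup_{j>k}U_j .
\]
The polyhedron $D^k$ is a ball of dimension $n-2-k$ with boundary in $\de D$. By \eqref{carrier} and \eqref{vanish}, $Z_k=F_\#[D^k\times\Sigma]$ is a cycle in $Y_k$.

For $k\leq n-3$, the set $Y_k$ is the union of the two open sets
\[
U_1\cap\dots\cap U_{k+1}\qquad\text{and}\qquad U_1\cap\dots\cap U_k\cap\bigcup_{j>k+1}U_j ,
\]
whose intersection is $Y_{k+1}$. The polyhedron $D^{k+1}$ cuts $D^k$ into two parts, according to whether $b_{k+1}$ is at least or at most $\max_{j>k+1}b_j$. By \eqref{carrier}, $F$ sends the corresponding parts of $D^k\times\Sigma$ into these two open sets. By \eqref{vanish}, the Mayer--Vietoris boundary map therefore sends $[Z_k]$ to $\pm[Z_{k+1}]$.

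Now $D^{n-2}$ is the barycenter of $D$, so $Z_{n-2}=\pm[\Sigma]$. This class is non-zero by \eqref{nonzero}. Hence $[Z_0]\neq0$.
\end{proof}

The next lemma is the filling argument of Almgren \cite{Alm} and Gromov \cite{Gro}.

\begin{lemma}\label{waist}
There is $\varepsilon_*>0$, depending only on $\M$, with the following property. Let $p>2$, and let $v:D\to\X^p$ be continuous, equal to $F$ on $\de D$, and homotopic to $F$ relative to $\de D$. Then $\max_b\Area(v_b)\geq\varepsilon_*$.
\end{lemma}
\begin{proof}
Suppose that all areas are less than $\varepsilon_*$. Approximate $v-F$, uniformly in $b$ in the $W^{1,p}$ norm, by a smooth function on $D\times\Sigma$ that vanishes near $\de D\times\Sigma$. Adding $F$ and applying $\Pi$, we may assume that $v$ is smooth on $D\times\Sigma$. The homotopy gives $v_\#[D\times\Sigma]=F_\#[D\times\Sigma]\neq0$.

Triangulate $D$ so finely that $c(\sigma)=v_\#[\sigma\times\Sigma]$ has mass less than $\varepsilon_*$ for every simplex $\sigma$. For vertices this is our assumption. We have $\de c(\sigma)=c(\de\sigma)$, and $c(\sigma)=0$ for $\sigma\subset\de D$ by \eqref{vanish}.

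By induction on $\dim\sigma$, use (FF) to choose integral currents $e(\sigma)$ with
\[
\de e(\sigma)=c(\sigma)-e(\de\sigma),
\]
taking $e(\sigma)=0$ for $\sigma\subset\de D$. At each stage the right side is a cycle. Its mass is bounded by a function of $\varepsilon_*$ that depends only on $\M$ and tends to zero with $\varepsilon_*$. So for small $\varepsilon_*$ the induction reaches the top dimension, where (FF) says that $c(\sigma)=e(\de\sigma)$. Summing over the top simplices gives $v_\#[D\times\Sigma]=e(\de D)=0$, a contradiction.
\end{proof}

\subsection{Min-max setup}

Fix an interval $[s_1,s_2]\subset(0,\infty)$. Choose $0<\varepsilon<\min\{\varepsilon_1,\varepsilon_*\}$ with $C_1\varepsilon^{1/2}\leq s_1/4$. By Lemma \ref{small},
\begin{equation}\label{flat}
|V^\flat(u)|\leq\tfrac{s_1}4\Area(u)\qquad\text{if }\Area(u)\leq\varepsilon .
\end{equation}

Let $h_b=F_b^*g+\rho\,h_0$, where $h_0$ is a fixed metric on $\Sigma$ and $\rho>0$. Take $\tau_b$ and $f_b$ from (T1), and define the reference family
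\[
z^0_b=(F_b\circ f_b,\tau_b).
\]
The map $F_b$ is $1$-Lipschitz on $(\Sigma,h_b)$, so $E(z_b^0)\leq\Area(\Sigma,h_b)$. On $\de D$ this area is $O(\sqrt\rho)$, by the rank condition. We fix $\rho$ so that $E(z^0_b)\leq\varepsilon/10$ on $\de D$.

Let $\cP_\alpha$ be the set of continuous maps $z:D\to\X^{2\alpha}\times\T$ that agree with $z^0$ on $\de D$ and are homotopic to $z^0$ relative to $\de D$. Note that $\cP_{\alpha'}\subset\cP_\alpha$ for $\alpha'>\alpha$. Fix $b_0\in\de D$. Since $D$ is simply connected, $V(z_b)$ is well defined along each family once we require $V(z_{b_0})=0$. Equivalently, we lift the families to the universal cover, with base point $z^0_{b_0}$.

For integers $k,m$ and $s\in[s_1,s_2]$ put
\[
\alpha(s)=1+e^{ks-k^2},\qquad\delta(s)=e^{ms-m^2},\qquad\A_s=\A_{\alpha(s),\delta(s)},\qquad\F_s=s\A_s+V ,
\]
and define the width
\[
w_{k,m}(s)=\inf_{z\in\cP_{\alpha(s)}}\ \max_{b\in D}\F_s(z_b).
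\]
As $k,m\to\infty$ we have $\alpha(s)\to1$ and $\delta(s)\to0$, uniformly in $s$. So there are $k_0$ and $C_0$ such that, for all $k,m\geq k_0$ and $s\in[s_1,s_2]$,
\begin{equation}\label{bounds}
\alpha(s)<\alpha_0,\qquad\A_s(z^0_b)\leq\varepsilon/5\ \text{ on }\de D,\qquad0\leq w_{k,m}(s)\leq C_0 .
\end{equation}
The lower bound holds because $\F_s(z_{b_0})\geq0$. From now on $k,m\geq k_0$. The function $w_{k,m}$ is non-decreasing, since $\F_s$ increases with $s$ and the class $\cP_{\alpha(s)}$ shrinks.

\begin{lemma}\label{low}
If $z\in\cP_{\alpha(s)}$ and $\A_s(z_b)\leq\varepsilon/5$, then $\F_s(z_b)\leq\max_D\F_s\circ z-s_1\varepsilon/2$. In particular, this holds for all $b\in\de D$.
\end{lemma}
\begin{proof}
Write $z=(u,\tau)$. Lemma \ref{waist} applies to the family $b\mapsto u_b\circ f_b^{-1}$, so some slice has area greater than $\varepsilon$. Join $b$ to that slice by a path in $D$, and let $b'$ be the first point with $\Area(u_{b'})=\varepsilon$. By Lemma \ref{small}, $V-V^\flat$ takes the same value at $b$ and $b'$. By \eqref{convex} and \eqref{flat},
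\[
\F_s(z_{b'})-\F_s(z_b)\geq s\varepsilon-\frac{s\varepsilon}4-\frac{s\varepsilon}5-\frac{s\varepsilon}{20}=\frac{s\varepsilon}2 .\qedhere
\]
\end{proof}

The following lemma is our form of the two-parameter monotonicity argument of \cite[Section 5]{GL}.

\begin{lemma}\label{mono}
Let $s\in(s_1,s_2)$, and suppose that $w=w_{k,m}$ is differentiable at $s$ with $w'(s)<\Lambda$. For every small $\eta>0$ there is $z\in\cP_{\alpha(s)}$ with $\max_D\F_s\circ z\leq w(s)+\eta$ and with the following property. If $\F_s(z_b)\geq w(s)-\eta$, then $b\notin\de D$, and at $z_b$ we have
\begin{equation}\label{key}
\frac\varepsilon5\leq\A_s,\qquad\A_s+sk(\alpha-1)\cS_\alpha+sm\,\delta P\leq4\Lambda ,
\end{equation}
where $\alpha=\alpha(s)$ and $\delta=\delta(s)$.
\end{lemma}
\begin{proof}
Let $t=\eta/(2\Lambda)$. For small $\eta$ we have $w(s+t)\leq w(s)+\Lambda t$. So there is $z\in\cP_{\alpha(s+t)}\subset\cP_{\alpha(s)}$ with
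\[
\max_D\F_s\circ z\leq\max_D\F_{s+t}\circ z\leq w(s)+\eta .
\]
Suppose that $\F_s(z_b)\geq w(s)-\eta$. If $2\eta<s_1\varepsilon/2$, Lemma \ref{low} gives $\A_s(z_b)>\varepsilon/5$, and so $b\notin\de D$.

Next, $\alpha(s+t)-\alpha\geq tk(\alpha-1)$ and $\delta(s+t)-\delta\geq tm\delta$. By \eqref{convex}, at $z_b$,
\[
4\Lambda t=2\eta\geq\F_{s+t}-\F_s=t\A_{s+t}+s(\A_{s+t}-\A_s)\geq t\bigl(\A_s+sk(\alpha-1)\cS_\alpha+sm\,\delta P\bigr).\qedhere
\]
\end{proof}

\subsection{The deformation argument}

\begin{lemma}\label{crit}
Under the assumptions of Lemma \ref{mono}, the functional $\A_s+s^{-1}V$ has a critical point that satisfies \eqref{key}.
\end{lemma}
\begin{proof}
We work on the universal cover of the relevant component of $\X^{2\alpha}\times\T$. This is a complete Finsler manifold on which $\F_s$ is a $C^1$ function. Take $z$ from Lemma \ref{mono}, and let
\[
K_\eta=\{z_b:\F_s(z_b)\geq w(s)-\eta\}.
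\]
We claim that $\|d\F_s\|\leq8\sqrt\eta$ at some point within distance $2\sqrt\eta$ of $K_\eta$.

If not, on the open $2\sqrt\eta$-neighborhood of $K_\eta$ there is a locally Lipschitz pseudo-gradient field $Y$ with $\|Y\|\leq1$ and $d\F_s(Y)\leq-4\sqrt\eta$ \cite{Pal}. By completeness, its flow lines starting in $K_\eta$ exist up to time $\sqrt\eta$. Choose a continuous $\psi:D\to[0,1]$ that vanishes where $\F_s(z_b)\leq w(s)-\eta$ and equals $1$ where $\F_s(z_b)\geq w(s)-\eta/2$. Flow each $z_b$ for time $\psi(b)\sqrt\eta$. This fixes the boundary values, so the new family lies in $\cP_\alpha$. On it
\[
\F_s\leq\max\{w(s)+\eta-4\eta,\ w(s)-\eta/2\}<w(s),
\]
which is impossible. The claim follows.

Let $\eta\to0$. We obtain slices $y_j$ satisfying \eqref{key}, and points $y_j'$ with $\operatorname{dist}(y_j,y_j')\to0$ and $\|d\F_s(y_j')\|\to0$. Project them to $\X^{2\alpha}\times\T$. By \eqref{key} the $y_j$ stay in a bounded set, so $\A_s(y'_j)$ is bounded. By Lemma \ref{PS}, a subsequence of $y_j'$ converges to a critical point, and $y_j$ has the same limit. The functions $\A_s$ and $P$ are continuous, and $\cS_\alpha$ is lower semicontinuous by Fatou's lemma. So \eqref{key} holds in the limit.
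\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By monotonicity and \eqref{bounds}, $\int_{s_1}^{s_2}w_{k,m}'\,ds\leq C_0$. Applying Fatou's lemma twice gives
\[
\int_{s_1}^{s_2}\liminf_{m\to\infty}\,\liminf_{k\to\infty}w'_{k,m}(s)\,ds\leq C_0 .
\]
So for almost every $s$ all the $w_{k,m}$ are differentiable at $s$ and the integrand is finite. Fix such an $s$, choose $\Lambda$ larger than the integrand, and put $\lambda=1/s$.

There are infinitely many $m$ for which $w'_{k,m}(s)<\Lambda$ holds for infinitely many $k$. Fix such an $m$. Lemma \ref{crit} gives critical points of $\A_{\alpha,\delta}+\lambda V$, with $\delta=e^{ms-m^2}$ fixed and $\alpha\to1$ as $k\to\infty$. By \eqref{key},
\[
\frac\varepsilon5\leq E_\alpha+\delta P\leq4\Lambda,\qquad(\alpha-1)\cS_\alpha\leq\frac{4\Lambda}{sk},\qquad\delta P\leq\frac{4\Lambda}{sm}.
\]
Apply Proposition \ref{alpha}. If its first alternative occurs for some $m$, we are done. Otherwise, for each of our $m$, there is a solution $u_m$ of \eqref{sys} on a Riemann surface of genus $\mg(\M)$ with
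\[
\frac\varepsilon5-\frac{4\Lambda}{sm}\leq E(u_m)\leq4\Lambda,\qquad\|\Phi(u_m)\|_{L^1}\leq Ce^{ms-m^2}.
\]
Letting $m\to\infty$, Theorem \ref{cpt} gives a $\lambda\Omega$-surface of genus at most $\mg(\M)$.

The interval $[s_1,s_2]$ was arbitrary, so the theorem holds for almost every $\lambda>0$. Reversing the orientation of the domain covers $\lambda<0$.
\end{proof}

\begin{rmk}\label{area}
By Proposition \ref{alpha} and Theorem \ref{cpt}, any common upper bound for $\A_s$ at the critical points used above is also an upper bound for the area of the resulting surface.
\end{rmk}

\section{The exceptional values}\label{s:exc}

\begin{proof}[Proof of Theorem \ref{every}]
It is enough to find $\lambda_j\to1$ and $\lambda_j\Omega$-surfaces of genus at most $\mg(\M)$ with bounded area. Their areas are bounded below by Lemma \ref{facts}(4), and Theorem \ref{cpt} then applies.

In case (1), take $\|\beta\|<s_1<1<s_2$. The slice over $b_0$ has rank at most one, so our normalization gives $V(u)=\int_\Sigma u^*\beta$. Hence $|V|\leq\|\beta\|\Area\leq\|\beta\|\A_s$. For $\eta\leq1$, every slice of the families in Lemma \ref{mono} satisfies
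\[
(s_1-\|\beta\|)\A_s\leq\F_s\leq C_0+1 .
\]
This bound passes to the critical points of Lemma \ref{crit}, and it is independent of $s$, $k$ and $m$. By Remark \ref{area}, the surfaces obtained for almost every $s\in[s_1,s_2]$ have uniformly bounded area.

In case (2), take $\lambda_j\to1$ for which Theorem \ref{main} holds. By the Gauss equation, the corresponding surfaces have Gauss curvature at most $-\kappa^2+\lambda_j^2\|\Omega\|^2/4$. Branch points only increase the total curvature in the Gauss--Bonnet formula. Therefore
\[
\bigl(\kappa^2-\lambda_j^2\|\Omega\|^2/4\bigr)\Area\leq4\pi(\mg(\M)-1),
\]
and the coefficient on the left tends to a positive number.
\end{proof}

The last proof counts tangencies with a family of solutions. This argument goes back to H. Hopf; see J. A. Gálvez and P. Mira \cite{GM} for a general form of it.

\begin{proof}[Proof of Proposition \ref{sharp}]
Let $N$ be the unit normal of a smooth co-oriented foliation of $\mathbb S^3$ by surfaces, such as the Reeb foliation. Put $\beta=-\iota_N\vol$ and $h=-\dv N$. Then $\|\beta\|=1$ and $d\beta=h\vol$.

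Suppose that $u:\mathbb S^2\to\mathbb S^3$ is a $d\beta$-surface. By Lemma \ref{facts}(2), its unit normal $\nu$ is smooth. Away from the branch points, its shape operator $A=-\nabla\nu$ has trace $h\circ u$. The complex line bundle $L=\nu^\perp$ has degree at least $2$, because $du:T\mathbb S^2\to L$ is complex linear with isolated zeros of positive order.

The bundle $N^\perp$ is trivial, so $\mathbb S^3$ has an oriented orthonormal frame $(X_1,X_2,N)$. In this frame $\nu$ is a map to the unit sphere of $\R^3$, and $L$ is the pull-back of the tangent bundle of that sphere. Hence $\deg\nu\geq1$.

Let $\xi=N-\langle N,\nu\rangle\nu$, a section of $L$. It is the pull-back of a vector field with a zero of index $1$ at the pole $N$. So at an isolated point of $\{\nu=N\}$, the local degree of $\nu$ equals the index of $\xi$.

Away from the branch points, $\nabla^L\xi=T\circ du$, where
\[
T(X)=\operatorname{proj}_L(\nabla_XN)+\langle N,\nu\rangle A(X),\qquad X\in L .
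\]
The complex linear part of $T$ is determined by the trace and the antisymmetric part of $T$. Since $A$ is symmetric with trace $h\circ u$, both are smooth functions of $(u,\nu)$ alone. Both vanish when $\nu=N$: the trace is then $\dv N+h=0$, and $\nabla N$ is symmetric on the integrable distribution $N^\perp$.

Consequently, near a point with $\nu=N$ and in a local unitary frame of $L$,
\[
|\de_z\xi|\leq C|\xi| .
\]
By continuity this also holds at branch points. The similarity principle \cite{Bers}, applied to $\bar\xi$, shows that either $\xi$ vanishes near the point or the zero is isolated and has negative index. By connectedness, either $\nu\equiv N$, or the pole has finitely many preimages, all of negative local degree. In both cases $\deg\nu\leq0$, a contradiction.
\end{proof}

\end{document}
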